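\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title[A two-term Weyl formula on arbitrary Neumann domains]{A two-term Weyl formula for Schr\"odinger operators with Neumann boundary conditions on arbitrary domains}
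\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35P15, 35P20}
\keywords{Neumann Laplacian, rough domains, Weyl's law, Weyl--Berry problem, virtual mass.}

\begin{document}

\begin{abstract}
We prove a non-asymptotic Weyl formula for the Neumann Laplacian with an integrable potential on every open set of finite measure in $\R^d$, $d\ge2$. The number of eigenvalues below $\lambda$ is the phase space volume plus the number of states trapped by the boundary. The error is controlled by the virtual mass of the boundary and the $L^1$-norm of the potential, with a constant depending only on $d$. It follows that on every such set the remainder in Weyl's law is bounded by the remainder in the heat trace, and we obtain a necessary and sufficient condition for each power bound on the remainder. We also give an example in which the Minkowski dimension of the boundary predicts the wrong order.
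\end{abstract}

\maketitle

\section{Introduction}

Semiclassical analysis counts quantum states by measuring phase space. For a free particle in $\om\subset\R^d$ with Neumann boundary conditions, it predicts that the number of states with energy below $\lambda$ is
\begin{equation}\label{eq:weyl}
N(-\Delta^N_\om-\lambda)\approx L_d|\om|\lambda^{d/2},\qquad L_d:=(2\pi)^{-d}|B_1(0)|.
\end{equation}
A rough boundary interferes with this prediction in two ways. It scatters the waves which travel through the bulk, and it may carry states of its own, in spikes or behind narrow passages, which phase space does not see. These states can outnumber those of the bulk. In this paper we separate the two effects and determine the size of the error in \eqref{eq:weyl}, with no assumption on the boundary.

\subsection{Main results}
Throughout, $d\ge2$ and $\om\subset\R^d$ is a non-empty open set of finite measure. We write $N(\cdot)$ for the maximal dimension, possibly infinite, of a subspace on which a quadratic form is negative definite. For real $V\in L^1(\om)$, the form of $-\Delta^N_\om+V$ is taken on $\cD:=\{u\in H^1(\om)\mid\int_\om|V||u|^2<\infty\}$. The remainders in Weyl's law and in the heat trace are
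\begin{align*}
R(\lambda)&:=N(-\Delta^N_\om-\lambda)-L_d|\om|\lambda^{d/2},\\
Z(\lambda)&:=\Tr e^{\Delta^N_\om/\lambda}-|\om|\Big(\frac{\lambda}{4\pi}\Big)^{d/2}=\int_0^\infty R(s\lambda)e^{-s}\dd s .
\end{align*}

Weyl's law \cite{Weyl} is the statement $R(\lambda)=o(\lambda^{d/2})$. For smooth domains one has $R(\lambda)=O(\lambda^{(d-1)/2})$, with a second term under a dynamical condition \cite{Seeley,Ivrii}. For Lipschitz domains, bracketing gives Courant's bound $O(\lambda^{(d-1)/2}\log\lambda)$ \cite{Courant,NS}, and two-term asymptotics hold for the heat trace \cite{Brown} and for Riesz means \cite{FL}. For classes of fractal domains, $R$ is bounded in terms of the Minkowski dimension of the boundary \cite{Metivier,Lapidus,KS}. Finding the true order of $R$ is known as the Weyl--Berry problem.

Without regularity the Neumann Laplacian may have essential spectrum \cite{HSS}. On $\gamma$-H\"older domains, Netrusov and Safarov \cite{NS} proved the order-sharp bound $R(\lambda)=O(\lambda^{(d-1)/(2\gamma)})$ and showed that Weyl's law can fail for $\gamma\le(d-1)/d$. Netrusov \cite{Netrusov} characterised the planar subgraphs for which it holds. Dietze \cite{Dietze}, whose paper is our starting point, proved a Cwikel--Lieb--Rozenblum bound and Weyl's law for Schr\"odinger operators on H\"older domains. She also showed that a potential in $L^{d/2}$ can bind too many states in the spikes of the boundary. For horns and tree-like domains, states of this kind are described by one-dimensional operators \cite{JMS,EH}.

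Each of these results concerns a particular class of domains, and the general upper bounds assign a cost to every cube of the size of a wavelength that meets the boundary. This can be far from the truth.

\begin{theorem}[Example with a remainder below the Minkowski order]\label{th:example}
Let $\om_0$ be a bounded Lipschitz domain. Let $B_i=B(x_i,r_i)$ be a non-empty family of balls, locally finite in $\om_0$, such that the balls $B(x_i,2r_i)\subset\om_0$ are disjoint. Set
\[
\om:=\om_0\setminus\bigcup_i\overline{B_i},\qquad F(\lambda):=\sum_i\min\big\{(r_i\sqrt\lambda)^d,(r_i\sqrt\lambda)^{d-1}\big\}.
\]
Then $|R(\lambda)|\le C_\om F(\lambda)$ and $C_\om^{-1}F(\lambda)\le Z(\lambda)\le C_\om F(\lambda)$ for $\lambda\ge1$. In particular, $R(\lambda)=O(\lambda^{(d-1)/2})$ if and only if $\sum_ir_i^{d-1}<\infty$. This can happen while $\partial\om$ has inner Minkowski dimension $d$.
\end{theorem}

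Our main result identifies the two quantities that govern the remainder in general. Functions on $\om$ are always extended by zero.

\begin{definition}[Virtual mass and trapped states]\label{de:MT}
For $\lambda>0$ and real $V\in L^1(\om)$, let
\begin{align*}
M(\lambda)&:=\lambda^{d/2}\sum_{j=1}^d\ \sup_{0\ne u\in H^1(\om)}\frac{\big|\int_\om\partial_ju\big|^2}{\int_\om(|\nabla u|^2+\lambda|u|^2)},\\
T(\lambda,V)&:=N\big(-\Delta^N_\om+1_\om(2\lambda+\Delta_{\R^d})_+1_\om-\lambda+V\big),\qquad T(\lambda):=T(\lambda,0).
\end{align*}
\end{definition}

At $\lambda=0$, and for the exterior of a body, the sum in $M$ is the trace of the virtual mass tensor of hydrodynamics \cite{SS}. Here it has the role that capacity has for Dirichlet conditions, compare \cite{BC}. We will see in Lemma \ref{le:mass} that
\begin{equation}\label{eq:layer}
M(\lambda)\le2d\,\lambda^{d/2}\big|\{x\in\om\mid\dist(x,\partial\om)<\lambda^{-1/2}\}\big|,
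\end{equation}
so $M(\lambda)=o(\lambda^{d/2})$ for every $\om$.

The non-local term in $T$, familiar from Berezin's inequality \cite{Berezin}, raises the energy of every plane wave to at least $2\lambda$. With Dirichlet conditions no state below $\lambda$ would remain. Thus $T(\lambda)$ counts states that exist only because the boundary is free.

\begin{theorem}[Two-term Weyl formula]\label{th:main}
There is a constant $C_d$, depending only on $d$, with the following property. Let $\om\subset\R^d$ be open with finite measure, let $V\in L^1(\om)$ be real, and let $\lambda>0$ and $0<\eps\le\frac14$. Then, with $E:=M(\lambda)+\lambda^{d/2-1}\|V\|_1$,
\begin{align*}
N(-\Delta^N_\om-\lambda+V)&\ge L_d|\om|\lambda^{d/2}+T\big((1-\eps)\lambda,V+\eps|V|\big)-C_d\,\eps^{-1}E,\\
N(-\Delta^N_\om-\lambda+V)&\le L_d|\om|\lambda^{d/2}+T\big((1+\eps)\lambda,V-\eps|V|\big)+C_d\,\eps^{-1}E.
\end{align*}
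In particular,
\begin{equation}\label{eq:main0}
T((1-\eps)\lambda)-C_d\,\eps^{-1}M(\lambda)\le R(\lambda)\le T((1+\eps)\lambda)+C_d\,\eps^{-1}M(\lambda).
\end{equation}
\end{theorem}

The formula applies whether or not Weyl's law holds, and both main terms have coefficient one. On a $\gamma$-H\"older domain with $\gamma<1$, \eqref{eq:layer} gives $M(\lambda)=O(\lambda^{(d-\gamma)/2})$. This is of strictly lower order than $\lambda^{(d-1)/(2\gamma)}$, so at the order of the Netrusov--Safarov bound the remainder consists of trapped states alone.

The next theorem shows that the resulting upper bound on $R$ has the right order for every individual domain.

\begin{theorem}[The heat trace controls the counting function]\label{th:heat}
For every open set $\om\subset\R^d$ of finite measure and every $\lambda>0$,
\[
M(\lambda)+T(\lambda)\le C_dZ(\lambda)\qquad\text{and}\qquad|R(\lambda)|\le C_dZ(\lambda).
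\]
\end{theorem}

So $R$ is bounded pointwise by its own Abel mean. Tauberian remainder theorems cannot give this, since they turn a power saving in the heat trace into a logarithmic saving only, see the discussion in \cite{FL}.

\begin{corollary}[The Weyl--Berry problem for Neumann conditions]\label{co:rates}
Let $\alpha>0$ and $\lambda\to\infty$.
\begin{enumerate}[(i)]
\item The statements $R=O(\lambda^\alpha)$, $Z=O(\lambda^\alpha)$ and $M+T=O(\lambda^\alpha)$ are equivalent, and likewise with $o$ in place of $O$. In particular, Weyl's law holds if and only if $T=o(\lambda^{d/2})$.
\item Suppose that $M=o(\lambda^\alpha)$, and let $c\ge0$. Then
\[
\lambda^{-\alpha}R(\lambda)\to c\iff\lambda^{-\alpha}T(\lambda)\to c\iff\lambda^{-\alpha}Z(\lambda)\to c\,\Gamma(1+\alpha).
\]
\end{enumerate}
\end{corollary}

Part (ii) applies to every $\gamma$-H\"older domain when $\alpha>(d-\gamma)/2$. On extension domains the situation is reversed, and the virtual mass alone decides the order.

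\begin{theorem}[Extension domains]\label{th:ext}
Suppose there is a linear extension operator $\cE:H^1(\om)\to H^1(\R^d)$ that is bounded both in the $H^1$-norm and in the $L^2$-norm. Then for $\lambda\ge1$,
\[
|R(\lambda)|\le C_\om M(\lambda),\qquad C_d^{-1}M(\lambda)\le Z(\lambda)\le C_\om M(\lambda).
\]
Moreover, $N(-\Delta^N_\om-\lambda+V)=L_d|\om|\lambda^{d/2}+O(M(\lambda))$ for every fixed real $V$ such that $|V|$ is infinitesimally form bounded with respect to $-\Delta^N_\om$.
\end{theorem}

Bounded Lipschitz domains have such an operator \cite[Chapter VI]{Stein}. By \eqref{eq:layer}, this special case gives Courant's bound without the logarithm.

Theorem \ref{th:main} has two limitations. If the potential differs from the constant $-\lambda$ by an amount of order $\lambda$ on a set of fixed measure, then $E$ is of leading order. Hence the theorem does not replace the strong coupling estimates of \cite{Dietze}. Also, the contribution of order $M$ is estimated but not evaluated, so we obtain neither the surface coefficient for smooth domains nor P\'olya's inequality $R\ge0$.

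\subsection{Main ingredients of Theorem \ref{th:main}}\label{ss:ingredients}
The dilation $x\mapsto\sqrt\lambda\,x$ reduces the theorem to $\lambda=1$, and we write $M:=M(1)$. Let
\[
\rho(x):=(1+|x|)^{-d-3},\qquad\theta:=\rho*1_{\om^c},\qquad P:=\int_\om\theta .
\]
Let $\cB$ be the space of $v\in L^2(\R^d)$ whose Fourier transform is supported in $\{|\xi|\le3\}$, and let $N_\cB$ denote the index of a form restricted to $\cB$.

We do not cover $\om$ by small domains. Instead, we write $u\in\cD$ as $u=v|_\om+z$, where $v\in\cB$ is a wave on the whole space and $z$ is the trapped part. The two parts interact through the normal derivative of $v$ on $\partial\om$. On an arbitrary open set this interaction is still given by the functionals $u\mapsto\int_\om\partial_ju$. It can therefore be bounded by a potential acting on $v$ whose $L^1$-norm is of order $M$. This leads to the following lemma.

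\begin{lemma}[Decoupling]\label{le:decouple}
Let $\lambda=1$. There are $A=A(d)\ge1$ and non-negative functions $W_\pm$ on $\R^d$ with $\|W_\pm\|_1\ls E/\eps$ such that
\begin{align*}
N(-\Delta^N_\om-1+V)&\ge T(1-\eps,V+\eps|V|)+N(-\Delta-1+A\theta+W_-),\\
N(-\Delta^N_\om-1+V)&\le T(1+\eps,V-\eps|V|)+N_\cB(-\Delta-1+2\cdot1_{\om^c}-W_+)+CP/\eps .
\end{align*}
\end{lemma}

We then need Weyl's law on $\R^d$ with an error that is linear in the perturbation and contains no logarithm.

\begin{lemma}[Estimates on the whole space]\label{le:whole}
Let $A\ge1$ and $0\le W\in L^1(\R^d)$. Then
\begin{enumerate}[(a)]
\item $N(-\Delta-1+A\theta+W)\ge L_d|\om|-C(AP+\|W\|_1)$,
\item $N_\cB(-\Delta-1+2\cdot1_{\om^c}-W)\le L_d|\om|+C(P+\|W\|_1)$.
\end{enumerate}
\end{lemma}

To prove this, we treat one coordinate as time and count eigenvalues by the rotation of a matrix Pr\"ufer angle. A wave with transverse momentum $p$ rotates with speed $a(p)=(1-|p|^2)_+^{1/2}$. After normalising by $a^{1/2}$, the total speed is a trace whose time integral is exactly the Weyl term. The normalisation is singular for waves tangent to the time slices, but $1/a$ is integrable over the unit ball, and this suffices for all error terms. Matrix Pr\"ufer angles are classical \cite[Chapter 10]{Atkinson}. The area also appears as the total rotation of a unitary operator in the work of Tang and Wang \cite{TW} and Baur \cite{Baur} on simply connected planar domains, where the operator is a monodromy along the boundary.

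\begin{proof}[Proof of Theorem \ref{th:main}]
Insert Lemma \ref{le:whole} into Lemma \ref{le:decouple}, and use the bound $P\ls M$ from Lemma \ref{le:mass}(ii) below.
\end{proof}

\noindent\textbf{Structure of the paper.}
Section \ref{s:prelim} contains preliminaries on the virtual mass. Section \ref{s:slices} treats one-dimensional systems and operators on a slice. We prove Lemma \ref{le:whole} in Section \ref{s:whole} and Lemma \ref{le:decouple} in Section \ref{s:concl}. Theorem \ref{th:heat}, Corollary \ref{co:rates} and Theorem \ref{th:ext} are proved in Section \ref{s:order}, and Theorem \ref{th:example} in Section \ref{s:example}.

\medskip
\noindent\textbf{Notation.}
Constants $C,c>0$ and the constants in $\ls$ depend only on $d$ unless stated otherwise. The Fourier transform is unitary, $D=-i\nabla$, and inner products are linear in the second entry. An unlabelled norm of a function is the $L^2$-norm. For $u\in H^1(\om)$, $\nabla u$ is the gradient in $\om$. We put $q_0(v):=\int_{\R^d}(|\nabla v|^2-|v|^2)$.

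\section{Preliminaries}\label{s:prelim}

\subsection{Quadratic forms and Fourier multipliers}
We use the following standard facts. If $S$ is linear and $q_1(Su)\le q_2(u)$ for all $u$, then $N(q_2)\le N(q_1)$. Also $N(q_1\oplus q_2)=N(q_1)+N(q_2)$, so $N$ is subadditive. If $X$ is a Hilbert--Schmidt operator and $\delta>0$, then
\begin{equation}\label{eq:HS}
N\big(\delta\|u\|^2-\|Xu\|^2\big)\le\delta^{-1}\|X\|_{\HS}^2 .
\end{equation}

We have $\rho*\rho\ls\rho$, and hence $\rho*\theta\ls\theta$. For $\psi\in C_c^\infty(\R^d)$, the Cauchy--Schwarz inequality gives $|\psi(D)f|^2\le C_\psi\,\rho*|f|^2$. In particular, functions in $\cB$ are smooth and bounded with all their derivatives, and
\begin{equation}\label{eq:band}
|v|^2+|\nabla v|^2+|\nabla^2v|^2\ls\rho*|v|^2\qquad\text{for }v\in\cB .
\end{equation}
We fix a radial $\chi\in C_c^\infty(\{|\xi|<3\})$ with $0\le\chi\le1$ and $\chi=1$ for $|\xi|\le2$.

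\subsection{The virtual mass}
The definition of $M$ gives
\begin{equation}\label{eq:doubling}
M(s\lambda)\le\max\{s^{d/2},s^{d/2-1}\}M(\lambda)\qquad\text{for }s>0 .
\end{equation}

\begin{lemma}\label{le:mass}
\begin{enumerate}[(i)]
\item The bound \eqref{eq:layer} holds.
\item $P\ls M$.
\item There is $W_0\ge0$ with $\|W_0\|_1\ls M$ such that for all $v\in\cB$ and $z\in H^1(\om)$,
\[
\Big|\int_\om(\nabla\bar v\cdot\nabla z+z\Delta\bar v)\Big|^2\le\|z\|_{H^1(\om)}^2\int_{\R^d}W_0|v|^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Proof of (i).} The function $\varphi:=\min\{1,\sqrt\lambda\dist(\cdot,\om^c)\}$ belongs to $H^1_0(\om)$, so
\[
\int_\om\partial_ju=\int_\om(1-\varphi)\partial_ju-\int_\om u\,\partial_j\varphi .
\]
Both integrands vanish almost everywhere outside the layer in \eqref{eq:layer}, and the Cauchy--Schwarz inequality gives the claim.

\textbf{Proof of (ii).} The function $g_j:=-\partial_j(1-\Delta)^{-1}1_\om$ satisfies
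\[
\int_\om\partial_jg_j=\int\frac{\xi_j^2}{1+|\xi|^2}|\widehat{1_\om}|^2\dd\xi=\|g_j\|_{H^1(\R^d)}^2 .
\]
Using $g_j|_\om$ as a test function, we get $\int|\xi|^2(1+|\xi|^2)^{-1}|\widehat{1_\om}|^2\le M$. On the other hand,
\[
P=\frac12\iint\rho(y)\,|e^{i\xi\cdot y}-1|^2\,|\widehat{1_\om}(\xi)|^2\dd\xi\dd y,
\]
and $|e^{i\xi\cdot y}-1|^2\ls(1+|y|^2)|\xi|^2/(1+|\xi|^2)$.

\textbf{Proof of (iii).} Let $h_j\in H^1(\om)$ be the Riesz representative of $u\mapsto\int_\om\partial_ju$. Then $e:=1_\om\sum_j(|\nabla h_j|^2+|h_j|^2)$ has integral $M$. The integral in (iii) equals
\[
\sum_j\int_\om\partial_j(z\,\partial_j\bar v)=\sum_j\langle h_j,z\,\partial_j\bar v\rangle_{H^1(\om)} .
\]
By the product rule, its squared modulus is at most $C\|z\|_{H^1(\om)}^2\int e\,(|\nabla v|^2+|\nabla^2v|^2)$. By \eqref{eq:band}, we can take $W_0:=C\rho*e$.
\end{proof}

\subsection{Cut-off functions}
\begin{lemma}\label{le:cutoff}
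There are $\zeta_0,\zeta\in C_c^\infty(\R^d;[0,1])$ with $\zeta=1$ on $\supp\zeta_0$ such that
\[
\|\zeta\|_{C^2}\ls1,\qquad\int_{\R^d}\big(|\zeta-1_\om|+|\nabla\zeta|+|\nabla^2\zeta|\big)\ls P,
\]
and the same bounds hold for $\zeta_0$.
\end{lemma}

\begin{proof}
Let $h:=\eta*1_\om$ for a fixed mollifier $0\le\eta\in C_c^\infty$. Then $\|h-1_\om\|_1\ls P$, and $h$ tends to zero at infinity. Let $\Phi:[0,1]\to[0,1]$ be smooth, with $\Phi=0$ on $[0,\frac18]$ and $\Phi=1$ on $[\frac78,1]$. Then $\Phi(h)$ has compact support and $\|\Phi(h)\|_{C^2}\ls1$. At points where $|h-1_\om|<\frac18$, it equals $1_\om$ and its derivatives vanish. The remaining points form a set of measure $\ls P$. Now choose two such functions $\Phi_0,\Phi$ with $\Phi=1$ on $\supp\Phi_0$.
\end{proof}

\section{Estimates for slices}\label{s:slices}

\subsection{Oscillation of one-dimensional systems}
We need the following form of matrix oscillation theory.

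\begin{lemma}\label{le:osc}
Let $J=[t_0,t_1]$. Let $G_1,G_2,G$ be integrable functions on $J$ with values in the Hermitian $m\times m$ matrices, with $G_1>0$. Consider the form
\[
\int_J\big(\langle c',G_1^{-1}c'\rangle-\langle c,G_2c\rangle\big)\dd t
\]
on absolutely continuous functions for which it is finite. Let $n_N$ be its index, and let $n_D$ be its index under the condition $c(t_0)=c(t_1)=0$.
\begin{enumerate}[(a)]
\item If $G_1\ge G$ and $G_2\ge G$, then $n_N\ge\pi^{-1}\int_J\Tr G$.
\item If $G_1\le G$ and $G_2\le G$, then $n_D\le\pi^{-1}\int_J\Tr G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g(t):=1+\|G_2(t)\|$. The index is the number of negative eigenvalues $\mu$ of the regular Sturm--Liouville problem $-(G_1^{-1}c')'-G_2c=\mu gc$. All eigenvalues exceed $-1$. Let the matrices $X,Y$ solve
\[
Y'=G_1X,\qquad X'=-(G_2+\mu g)Y,
\]
with $(Y,X)(t_0)=(1,0)$ in case (a) and $(Y,X)(t_0)=(0,1)$ in case (b). Since
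\begin{equation}\label{eq:YX}
(Y^*X)'=X^*G_1X-Y^*(G_2+\mu g)Y,
\end{equation}
the matrix $Y^*X$ is Hermitian. So $F_\pm:=X\pm iY$ satisfy $F_\pm^*F_\pm=X^*X+Y^*Y=:\Gamma>0$, and $U:=F_+F_-^{-1}$ is unitary. The multiplicity of $\mu$ as an eigenvalue is $\dim\ker(U(t_1,\mu)+1)$ in case (a) and $\dim\ker(U(t_1,\mu)-1)$ in case (b). For $\partial\in\{\partial_t,\partial_\mu\}$, direct computation gives
\begin{equation}\label{eq:dU}
-iU^*\partial U=2(F_-^*)^{-1}(X^*\partial Y-Y^*\partial X)F_-^{-1},\qquad\Im U=2(F_-^*)^{-1}Y^*XF_-^{-1}.
\end{equation}
Let $\Theta(t,\mu)$ be the continuous argument of $\det U$ with $\Theta(t_0,\mu)=m\pi$ in case (a) and $\Theta(t_0,\mu)=0$ in case (b).

For $\mu=-1$ and $t>t_0$, we have $\Im U>0$ by \eqref{eq:YX}. So the eigenphases stay in $(0,\pi)$, and their sum is $\Theta(t,-1)$. At $t=t_1$,
\[
X^*\partial_\mu Y-Y^*\partial_\mu X=\int_JgY^*Y>0 .
\]
Hence the eigenphases continue to strictly increasing functions $\vartheta_j(\mu)$ with sum $\Theta(t_1,\mu)$. Counting their passages through odd, respectively even, multiples of $\pi$, we find
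\[
n_N\ge\sum_j\frac{\vartheta_j(0)-\pi}{2\pi},\qquad n_D\le\sum_j\frac{\vartheta_j(0)}{2\pi}.
\]
In each case the right-hand side is $(2\pi)^{-1}\int_J\partial_t\Theta(t,0)\dd t$. By \eqref{eq:dU},
\[
\partial_t\Theta(t,0)=2\Tr\big(G_1X\Gamma^{-1}X^*+G_2Y\Gamma^{-1}Y^*\big).
\]
The non-negative matrices $X\Gamma^{-1}X^*$ and $Y\Gamma^{-1}Y^*$ add up to $1$, because $F_\pm\Gamma^{-1}F_\pm^*=1$. Both claims follow.
\end{proof}

\subsection{Operators on a slice}
Write $x=(t,y)\in\R\times\R^{d-1}$ and let $p$ be the momentum dual to $y$. On $L^2(\R^{d-1})$ we use the Fourier multipliers
\[
a:=(1-|p|^2)_+^{1/2},\qquad\kappa:=\big|1-|p|^2\big|^{1/2},\qquad\Pi:=1_{\{|p|<1\}},
\]
and we put $\cK:=\operatorname{ran}\Pi$. We have
\begin{equation}\label{eq:level}
|\{p\mid\kappa(p)\le r\}|\ls r^2\qquad\text{for }0<r\le2,
\end{equation}
so $1/\kappa$ is locally integrable. Since $2\int a\dd p$ is the volume of the unit ball of $\R^d$, every $0\le w\in L^1(\R^{d-1})$ satisfies
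\begin{equation}\label{eq:traces}
\Tr_\cK a^{1/2}wa^{1/2}=\pi L_d\int w,\qquad\Tr_\cK a^{-1/2}wa^{-1/2}\ls\int w .
\end{equation}
For a Hilbert--Schmidt operator $S$ defined on $L^2(\R^{d-1})$, we set $\|S\|_*:=\|S\kappa^{-1/2}\|_{\HS}$.

\begin{lemma}[Commutator estimates]\label{le:comm}
Let $w\in C_c^\infty(\R^{d-1})$ be real.
\begin{enumerate}[(i)]
\item The operator $Y_w:=\frac12a^{-1/2}\Pi[a,[a,w]]\Pi a^{-1/2}$ on $\cK$ satisfies $\Tr|Y_w|\ls\|\nabla w\|_1$.
\item $\|[w,a]\|_*^2\ls\|w\|_{C^1}\|\nabla w\|_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Proof of (i).} Write $a=a(p)$ and $a'=a(p')$ for $|p|,|p'|<1$. Up to a constant, the kernel of $Y_w$ is
\[
\hat w(p-p')\frac{(a-a')^2}{\sqrt{aa'}}=i\sum_j\widehat{\partial_jw}(p-p')\,(p_j+p_j')\,K(p,p'),\qquad K(p,p'):=\frac{a-a'}{(a+a')\sqrt{aa'}}.
\]
Thus $Y_w$ is a sum of integrals, with weights $\partial_jw(y)\dd y$, of unitary conjugates of $p_jK+Kp_j$. It suffices to show that $K$ is trace class. We have $K=K_0-K_0^*$, where
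\[
K_0=\int_0^\infty\big|a^{1/2}e^{-sa}\big\rangle\big\langle a^{-1/2}e^{-sa}\big|\dd s .
\]
By \eqref{eq:level}, the two vectors have norms $\ls(1+s)^{-3/2}$ and $\ls(1+s)^{-1/2}$ in $L^2(\{|p|<1\})$. So the integral converges in trace norm.

\textbf{Proof of (ii).} We have $\|[w,a]\|_*^2=c\int|\hat w(k)|^2\Psi(k)\dd k$, where
\[
\Psi(k):=\int\frac{|a(p+k)-a(p)|^2}{\kappa(p)}\dd p .
\]
The function $\Psi$ is bounded. If $|k|\le1$, only $|p|\le2$ contributes, and there $\big||p+k|^2-|p|^2\big|\le5|k|$. Therefore
\[
|a(p+k)-a(p)|^2\ls\min\{|k|,\,|k|^2\kappa(p)^{-2}\}.
\]
With \eqref{eq:level}, we obtain $\Psi(k)\ls|k|^{3/2}$ for all $k$. Consequently,
\[
\|[w,a]\|_*^2\ls\int_{\R^{d-1}}\frac{\|w(\cdot+y)-w\|^2}{|y|^{d-1+3/2}}\dd y .
\]
The numerator is at most $2\min\{|y|^2,|y|\}\|w\|_{C^1}\|\nabla w\|_1$, which proves the claim.
\end{proof}

Modes with $|p|>1$ do not oscillate in $t$. For them a Birman--Schwinger bound is enough.

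\begin{lemma}\label{le:evan}
For a measurable family $S(t)$ of Hilbert--Schmidt operators, the form
\[
\int_\R\big(\|\partial_tg\|^2+\|\kappa g\|^2-\|S(t)g\|^2\big)\dd t,\qquad g\in H^1(\R^d),
\]
has index at most $\frac12\int\|S(t)\|_*^2\dd t$.
\end{lemma}

\begin{proof}
Substitute $u=(-\partial_t^2+\kappa^2)^{1/2}g$ and apply \eqref{eq:HS} to $X=S(-\partial_t^2+\kappa^2)^{-1/2}$. The Hilbert--Schmidt norm is computed from $(2\pi)^{-1}\int(\tau^2+\kappa^2)^{-1}\dd\tau=(2\kappa)^{-1}$.
\end{proof}

\section{Estimates on the whole space (Lemma \ref{le:whole})}\label{s:whole}

Let $\zeta_0,\zeta$ be as in Lemma \ref{le:cutoff}. Choose a compact interval $J$ such that $\supp\zeta$ lies in the interior of $J\times\R^{d-1}$.

\subsection{Lower bound}
\begin{proof}[Proof of Lemma \ref{le:whole}(a)]
Let $\cK_m\subset\cK$ be spanned, in momentum space, by the indicator functions of the dyadic cubes of side $2^{-m}$ that lie in $\{a\ge1/m\}$. The orthogonal projections $\Pi_m$ onto $\cK_m$ converge strongly to $\Pi$. On these cubes $|\nabla a|/a\le m^2$. Hence there are numbers $1\ge\beta_m\to1$ such that, on $\cK_m$,
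\begin{equation}\label{eq:G1}
G_1:=(\Pi_ma^{-1}\Pi_m)^{-1}\ge\beta_m\Pi_ma\Pi_m .
\end{equation}

For $c\in H^1(J;\cK_m)$, put $u(t):=a^{-1/2}c(t)$. We use $\zeta u$ as a trial function. With $w:=\zeta^2$, integration by parts gives
\[
q_0(\zeta u)=\int w(|\nabla u|^2-|u|^2)-\int\zeta\Delta\zeta\,|u|^2 .
\]
On each slice we have $\int w|\partial_tu|^2\dd y\le\langle c',G_1^{-1}c'\rangle$ and
\[
\int w(|u|^2-|\nabla_yu|^2)\dd y=\Re\langle u,wa^2u\rangle-\frac12\int\Delta_yw\,|u|^2\dd y .
\]
The identity $\frac12(wa^2+a^2w)=awa+\frac12[a,[a,w]]$ shows that
\[
\Re\langle u,wa^2u\rangle=\langle c,(a^{1/2}wa^{1/2}+Y_w)c\rangle .
\]
Let $W_1:=w(A\theta+W)+|\Delta\zeta|+|\Delta_yw|$. By Lemma \ref{le:cutoff}, $\|W_1\|_1\ls AP+\|W\|_1$. We have shown that
\[
q_0(\zeta u)+\int(A\theta+W)|\zeta u|^2\le\int_J\big(\langle c',G_1^{-1}c'\rangle-\langle c,Gc\rangle\big)\dd t,
\]
where
\[
G:=\Pi_m\big(\beta_ma^{1/2}wa^{1/2}-|Y_w|-a^{-1/2}W_1a^{-1/2}\big)\Pi_m .
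\]
Since $w\le1$, \eqref{eq:G1} gives $G\le G_1$. By Lemma \ref{le:osc}(a) with $G_2=G$, the index is at least $\pi^{-1}\int_J\Tr G$. As $m\to\infty$, \eqref{eq:traces} and Lemma \ref{le:comm}(i) yield the lower bound
\[
L_d\int_{\R^d}w-C\|\nabla w\|_1-C\|W_1\|_1\ge L_d|\om|-C'(AP+\|W\|_1).\qedhere
\]
\end{proof}

\subsection{Upper bound}
\begin{proof}[Proof of Lemma \ref{le:whole}(b)]
\textbf{Localisation.} Let $\zeta_1:=\sin(\pi\zeta_0/2)$ and $\zeta_2:=\cos(\pi\zeta_0/2)$. For $v\in\cB$, put $v_i:=\zeta_iv$. By the IMS formula, the form in (b) is at least
\[
q_0(v_1)+\|v_2\|_{H^1}^2-\int W_1|v|^2,\qquad W_1:=W+|\nabla\zeta_1|^2+|\nabla\zeta_2|^2+2\zeta_2^21_\om,
\]
and $\|W_1\|_1\ls P+\|W\|_1$.

Let $\chi_0$ be the multiplier $\chi(0,p/2)$ in the variable $y$. Then $v=\chi_0v=\chi_0\zeta_1v_1+\chi_0\zeta_2v_2$, so
\[
\int W_1|v|^2\le\sum_{i=1}^2\int\|S_i(t)v_i(t)\|^2\dd t,\qquad S_i:=\sqrt{2W_1}\,\chi_0\,\zeta_i .
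\]
Here $(S_i(t)g)(y)=\sqrt{2W_1(t,y)}\,\langle e_{t,y},g\rangle$ with $\|e_{t,y}\|_1+\|e_{t,y}\|_2\ls1$. As $1/\kappa\in L^1+L^\infty$, we have $\int|\hat e_{t,y}|^2/\kappa\ls1$. Therefore
\begin{equation}\label{eq:Si}
\int\|S_i(t)\|_*^2\dd t\ls P+\|W\|_1 .
\end{equation}
Since $\kappa^2\le1+|p|^2$, Lemma \ref{le:evan} shows that the terms containing $v_2$ have index $\ls P+\|W\|_1$. It remains to treat $q_1:=q_0(v_1)-\int\|S_1v_1\|^2\dd t$.

\medskip
\textbf{Splitting of the transverse momenta.} Let $w:=1-(1-\zeta)^2\ge\zeta^2$. Since $\zeta v_1=v_1$, we have $(1-\zeta)av_1=-[\zeta,a]v_1$. So on each slice
\[
\|av_1\|^2=\langle av_1,wav_1\rangle+\|[\zeta,a]v_1\|^2 .
\]
Let $S:=(S_1,[\zeta,a])$, an operator with values in $L^2\oplus L^2$. By Lemmas \ref{le:comm}(ii) and \ref{le:cutoff}, $S$ also satisfies \eqref{eq:Si}. Define
\[
f:=\Pi v_1,\qquad g:=\Pi^\perp v_1,\qquad c:=a^{1/2}f,\qquad k:=\partial_tf+2^{-1/2}\partial_tg .
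\]
On $\cK$, define $\tilde S:=Sa^{-1/2}$ and $G:=a^{1/2}wa^{1/2}+2\tilde S^*\tilde S$. We have
\[
q_0(v_1)=\int\big(\|\partial_tf\|^2+\|\partial_tg\|^2+\|\kappa g\|^2-\|av_1\|^2\big)\dd t
\]
and $\|Sv_1\|^2\le2\|\tilde Sc\|^2+2\|Sg\|^2$. It follows that
\begin{equation}\label{eq:split}
q_1\ge\int_J\big(\|k\|^2-\langle c,Gc\rangle\big)\dd t+\frac12\int\big(\|\partial_tg\|^2+\|\kappa g\|^2-4\|Sg\|^2\big)\dd t .
\end{equation}
The second form has index $\ls P+\|W\|_1$ by Lemma \ref{le:evan}.

\medskip
\textbf{The oscillating part.} Since $\partial_tv_1=\zeta\partial_tv_1$, we have
\[
c'=Bk,\qquad B:=a^{1/2}\zeta(\Pi+\sqrt2\,\Pi^\perp).
\]
On $\cK$ we have $\Pi^\perp\zeta a^{1/2}=\Pi^\perp[\zeta,a]a^{-1/2}$, and therefore
\[
BB^*=a^{1/2}\zeta^2a^{1/2}+a^{1/2}\zeta\Pi^\perp\zeta a^{1/2}\le G .
\]
Suppose that the first form in \eqref{eq:split} is negative definite on a subspace of $\cB$ of finite dimension $n$. Let $Q_m$ be projections of rank $m$ in $\cK$ that converge strongly to the identity, and put $G_m:=Q_m(G+m^{-2})Q_m$. From $Q_mBB^*Q_m\le G_m$ we get
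\[
\langle Q_mc',G_m^{-1}Q_mc'\rangle\le\|k\|^2 .
\]
Moreover, $\int_J\langle Q_mc,G_mQ_mc\rangle\to\int_J\langle c,Gc\rangle$ by dominated convergence, uniformly on the unit sphere of the subspace. The functions $c$ vanish at the ends of $J$. So for large $m$, Lemma \ref{le:osc}(b) with $G_1=G_2=G_m$ gives $n\le\pi^{-1}\int_J\Tr G_m$. Letting $m\to\infty$ and using \eqref{eq:traces}, we conclude that
\[
n\le L_d\int_{\R^d}w+\frac2\pi\int\|S(t)\|_*^2\dd t\le L_d|\om|+C(P+\|W\|_1).\qedhere
\]
\end{proof}

\section{Conclusion of Theorem \ref{th:main}}\label{s:concl}

By Section \ref{ss:ingredients}, only Lemma \ref{le:decouple} is left to prove. Let $\delta:=\eps/6$. We set $\Lambda:=2(1-\eps)$ for the lower bound and $\Lambda:=2(1+\eps)$ for the upper bound, so $\Lambda\in[\frac32,\frac52]$. For $z\in\cD$, define
\begin{gather*}
q(z):=\int_\om\big(|\nabla z|^2+(V-1)|z|^2\big),\qquad\phi(z):=\int(\Lambda-|\xi|^2)_+|\hat z|^2,\qquad\tilde q:=q+\phi,\\
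I(z):=\int_\om(1+|V|)|z|^2,\qquad H(z):=\|\nabla z\|^2+I(z).
\end{gather*}
Then $T(1\mp\eps,V\pm\eps|V|)=N(\tilde q\pm\eps I)$. Since $H\le\tilde q+2I$, we have
\begin{equation}\label{eq:absorb}
\tilde q+\delta H\le(1+\delta)(\tilde q+\eps I),\qquad\tilde q-2\delta H\ge(1-2\delta)(\tilde q-\eps I).
\end{equation}

\subsection{Interaction of a wave with the trapped part}
\begin{lemma}\label{le:inter}
There is $W\ge0$ with $\|W\|_1\ls E/\eps$ such that for all $v\in\cB$ and $z\in\cD$,
\[
\big|q(v|_\om+z)-q_0(v)-q(z)-2\Re\langle(-\Delta-1)v,z\rangle\big|\le\delta H(z)+\int_{\R^d}(C\theta+W)|v|^2 .
\]
\end{lemma}

\begin{proof}
The expression inside the modulus equals
\[
-\int_{\om^c}(|\nabla v|^2-|v|^2)+\int_\om V|v|^2+2\Re\int_\om V\bar vz+2\Re\int_\om(\nabla\bar v\cdot\nabla z+z\Delta\bar v).
\]
By \eqref{eq:band}, the first term is at most $C\int\theta|v|^2$ in modulus. The third is at most $\int|V|(\delta|z|^2+\delta^{-1}|v|^2)$. By Lemma \ref{le:mass}(iii), the last is at most $\delta\|z\|_{H^1(\om)}^2+\delta^{-1}\int W_0|v|^2$. So we can take $W:=\delta^{-1}(W_0+2|V|)$.
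\end{proof}

\subsection{Proof of Lemma \ref{le:decouple}}
\begin{proof}
\textbf{Lower bound.} Fix $\chi_1\in C_c^\infty(\{|\xi|^2<\frac54\})$ with $0\le\chi_1\le1$ and $\chi_1=1$ for $|\xi|\le1$. For $f\in H^1(\R^d)$, define $v\in\cB$ by
\[
\hat v:=\chi_1\Big(\frac{\Lambda-|\xi|^2}{\Lambda-1}\Big)^{1/2}\hat f .
\]
Then $|v|^2\ls\rho*|f|^2$, uniformly in $\Lambda$. For $z\in\cD$, the Cauchy--Schwarz inequality gives
\begin{align*}
q_0(v)+2\Re\langle(-\Delta-1)v,z\rangle&\le\phi(z)+\int\Big(|\xi|^2-1+\frac{(|\xi|^2-1)^2}{\Lambda-|\xi|^2}\Big)|\hat v|^2\\
&=\phi(z)+\int(|\xi|^2-1)\chi_1^2|\hat f|^2\le\phi(z)+q_0(f).
\end{align*}
Put $W_-:=C\rho*W$. By Lemma \ref{le:inter} and \eqref{eq:absorb},
\[
q(v|_\om+z)\le(1+\delta)(\tilde q+\eps I)(z)+q_0(f)+\int(A\theta+W_-)|f|^2
\]
for some $A=A(d)$. As $z$ and $f$ vary independently, the lower bound follows.

\medskip
\textbf{Upper bound.} For $u\in\cD$, let $v:=\chi(D)u\in\cB$ and $z:=u-v|_\om\in\cD$. On $\R^d$ we have
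\[
z=(1-\chi(D))u+1_{\om^c}v .
\]
The first summand has frequencies $|\xi|\ge2$. So it does not contribute to $\phi(z)$, and its inner product with $(-\Delta-1)v$ is $\int(|\xi|^2-1)\chi(1-\chi)|\hat u|^2\ge0$. By \eqref{eq:band},
\[
\phi(z)-2\Re\langle(-\Delta-1)v,z\rangle+2\int_{\om^c}|v|^2\le C\int\theta|v|^2 .
\]
Together with Lemma \ref{le:inter}, this gives
\begin{equation}\label{eq:up}
q(u)\ge(\tilde q-\delta H)(z)+q_0(v)+2\int_{\om^c}|v|^2-\int W|v|^2-C_1\int\theta|v|^2
\end{equation}
for some $C_1=C_1(d)$.

The weight $\theta$ is not integrable, so we use that $u$ is supported in $\om$. The last integral in \eqref{eq:up} is $\|Xu\|^2$, where $X:=\theta^{1/2}\chi(D)1_\om$. Since $\rho*\theta\ls\theta$, we have $\|X\|_{\HS}^2\ls P$ and $\|Xv\|^2\ls\int_\om\theta|v|^2$. Also $Xu=Xz+Xv$. With $W_+:=W+C\theta1_\om$, we obtain
\[
q(u)\ge(\tilde q-2\delta H)(z)+\big(\delta\|z\|^2-2C_1\|Xz\|^2\big)+\Big(q_0(v)+2\int_{\om^c}|v|^2-\int W_+|v|^2\Big).
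\]
By \eqref{eq:absorb}, the first form has index at most $T(1+\eps,V-\eps|V|)$. By \eqref{eq:HS}, the second has index $\ls P/\eps$. Finally, $\|W_+\|_1\ls E/\eps$ by Lemma \ref{le:mass}(ii).
\end{proof}

\section{The order of the remainder}\label{s:order}

\subsection{Proof of Theorem \ref{th:heat}}
\begin{proof}
We first show that $M(\lambda)\ls Z(\lambda)$, by keeping the defect in Jensen's inequality in the plane wave argument of Kr\"oger \cite{Kroger}. By scaling, we may take $\lambda=1$. Let $e_\xi(x):=e^{i\xi\cdot x}$, which belongs to $H^1(\om)$. Its spectral measure $\nu_\xi$ for $-\Delta^N_\om$ has mass $|\om|$ and first moment $|\xi|^2|\om|$. Plancherel's theorem gives
\[
Z(1)=(2\pi)^{-d}\iint\Big(e^{-\mu}-e^{-|\xi|^2}+e^{-|\xi|^2}(\mu-|\xi|^2)\Big)\dd\nu_\xi(\mu)\dd\xi .
\]
The integrand is non-negative, and for $|\xi|\le1$ it is $\gs(\mu-|\xi|^2)^2/(1+\mu)$. The $\nu_\xi$-integral of this last function is the squared norm of the functional
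\[
\ell_\xi(u):=\int_\om\big(\nabla\bar e_\xi\cdot\nabla u-|\xi|^2\bar e_\xi u\big)
\]
on $H^1(\om)$. For $|\xi|\le1$ we have $\ell_\xi(e_\xi g)=-i\xi\cdot\int_\om\nabla g$ and $\|e_\xi g\|_{H^1}^2\le3\|g\|_{H^1}^2$. With $h_j$ as in the proof of Lemma \ref{le:mass}, it follows that
\[
Z(1)\gs\int_{|\xi|\le1}\Big\|\sum_j\xi_jh_j\Big\|_{H^1(\om)}^2\dd\xi=cM(1).
\]

Now let $\lambda'\in[\lambda,\frac54\lambda]$. By \eqref{eq:main0}, $R(\mu)\ge-CM(\mu)$ for all $\mu>0$. For $\mu\in[\frac87\lambda',\frac43\lambda']$ we can take $\eps=1-\lambda'/\mu\in[\frac18,\frac14]$, which gives $R(\mu)\ge T(\lambda')-CM(\mu)$. Integrating against $\lambda^{-1}e^{-\mu/\lambda}\dd\mu$ and using \eqref{eq:doubling}, we get
\[
Z(\lambda)\ge cT(\lambda')-CM(\lambda).
\]
Hence $T(\lambda')\ls Z(\lambda)$. The choice $\lambda'=\lambda$ proves the first claim. The choice $\lambda'=\frac54\lambda$, together with \eqref{eq:main0}, proves the second.
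\end{proof}

\subsection{Proof of Corollary \ref{co:rates}}
\begin{proof}
\textbf{Proof of (i).} A bound on $Z$ passes to $M+T$ by Theorem \ref{th:heat}, and a bound on $M+T$ passes to $R$ by \eqref{eq:main0}. If $R=O(\lambda^\alpha)$, then monotonicity of the counting function gives $|R(\mu)|\le C_\om(1+\mu^\alpha)$ for all $\mu>0$. So a bound on $R$ passes to $Z$ by dominated convergence.

\textbf{Proof of (ii).} The first two statements are equivalent by \eqref{eq:main0}, if we let $\lambda\to\infty$ and then $\eps\to0$. The first implies the third by dominated convergence.

Assume the third, and let $r_\lambda(s):=\lambda^{-\alpha}R(s\lambda)$. By (i), $|r_\lambda(s)|\le C_\om(1+s^\alpha)$ for $\lambda\ge1$. For every integer $k\ge1$,
\[
\int_0^\infty r_\lambda(s)e^{-ks}\dd s=\frac{Z(\lambda/k)}{k\lambda^\alpha}\to\int_0^\infty cs^\alpha e^{-ks}\dd s .
\]
Thus $r_\lambda(s)e^{-s/2}$ converges weakly in $L^2(0,\infty)$ to $cs^\alpha e^{-s/2}$. Fix a small $\delta>0$. For $s\in[1+\delta,1+2\delta]$, apply \eqref{eq:main0} at $\lambda$ and at $s\lambda$ with $\eps=(s-1)/(s+1)$. Since $1+\eps=(1-\eps)s$, we get $r_\lambda(1)\le r_\lambda(s)+o(1)$, uniformly in $s$. Averaging in $s$ gives $\limsup r_\lambda(1)\le c(1+2\delta)^\alpha$. The interval $[1-2\delta,1-\delta]$ gives $\liminf r_\lambda(1)\ge c(1-2\delta)^\alpha$ in the same way. Finally, let $\delta\to0$.
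\end{proof}

\subsection{Proof of Theorem \ref{th:ext}}
\begin{proof}
Let $A_0\ge1$ bound both norms of $\cE$. We claim that for $\lambda\ge1$,
\begin{equation}\label{eq:notraps}
N\big(-\Delta^N_\om+1_\om(2\lambda+\Delta)_+1_\om-\tfrac54\lambda\big)\le C_{d,A_0}M(\lambda).
\end{equation}
We rescale to $\lambda=1$, after which $\cE$ still has $H^1$-norm at most $A_0$. Let $\phi$ be as in Section \ref{s:concl} with $\Lambda=2$, and let $\psi(\xi):=\chi(\xi/(15A_0))$. For $z\in H^1(\om)$, put
\[
v:=\psi(D)z,\qquad X_1z:=[\psi(D),1_\om]\cE z,\qquad X_2z:=\nabla v-\psi(D)(1_\om\nabla z).
\]
The kernel of the commutator shows that $\|X_1\|_{\HS}^2\le C_{d,A_0}P$. Moreover,
\[
\widehat{X_2z}(\xi)=-(2\pi)^{-d/2}\psi(\xi)\int_\om\nabla(e^{-i\xi\cdot x}z)\dd x,
\]
so $\|X_2\|_{\HS}^2\le C_{d,A_0}M$. Here both operators are defined on $H^1(\om)$.

Suppose that \eqref{eq:notraps} fails with a sufficiently large constant. By \eqref{eq:HS} and Lemma \ref{le:mass}(ii), there is then a $z$ with
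\[
\|z\|=1,\qquad\|\nabla z\|^2+\phi(z)<\tfrac54,\qquad\|X_1z\|\le\tfrac1{20},\qquad\|X_2z\|\le\tfrac1{20}.
\]
We have $z-v=1_\om(1-\psi(D))\cE z-X_1z$. Since $\psi=1$ for $|\xi|\le30A_0$ and $\|\cE z\|_{H^1}\le\frac32A_0$, we get $\|z-v\|\le\frac1{10}$. Using $|\xi|^2+(2-|\xi|^2)_+\ge2$ and $\phi(v)\le\phi(z)$, we obtain
\[
\tfrac9{10}\sqrt2\le\big(\|\nabla v\|^2+\phi(v)\big)^{1/2}\le\big(\|\nabla z\|^2+\phi(z)\big)^{1/2}+\|X_2z\|\le\tfrac{\sqrt5}2+\tfrac1{20}.
\]
This is false, so \eqref{eq:notraps} holds.

In particular, $T(\lambda)\le C_\om M(\lambda)$, and \eqref{eq:main0} gives $|R(\lambda)|\le C_\om M(\lambda)$ for $\lambda\ge1$. By \eqref{eq:doubling} and Lemma \ref{le:mass}(ii), $M(\lambda)\ge\lambda^{d/2-1}M(1)>0$ for $\lambda\ge1$. As $R$ is bounded on $(0,1]$, integration with \eqref{eq:doubling} yields $Z\le C_\om M$. The reverse bound is part of Theorem \ref{th:heat}.

Finally, let $|V|$ be infinitesimally form bounded. Then $V\in L^1(\om)$, since $1\in H^1(\om)$. For large $\lambda$, the number $T(\lambda,V-\frac14|V|)$ is at most the left-hand side of \eqref{eq:notraps}. The last claim now follows from Theorem \ref{th:main}.
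\end{proof}

\section{Example with a remainder below the Minkowski order (Theorem \ref{th:example})}\label{s:example}

\begin{proof}
Let $u\in H^1(\om)$ and $A_i:=B(x_i,2r_i)\setminus\overline{B_i}$. We extend $u$ into $B_i$ by subtracting its mean over $A_i$, reflecting across $\partial B_i$ with a cut-off, and adding the mean back. By scaling and the Poincar\'e inequality on $A_i$, the resulting function $\tilde u$ satisfies
\[
\|\tilde u\|_{L^2(B_i)}\ls\|u\|_{L^2(A_i)},\qquad\|\nabla\tilde u\|_{L^2(B_i)}\ls\|\nabla u\|_{L^2(A_i)}.
\]
The $A_i$ are disjoint, so $\tilde u\in H^1(\om_0)$. Composing with Stein's extension operator for $\om_0$, we see that Theorem \ref{th:ext} applies. It remains to compare $M$ with $F$. With $\ell_i:=\min\{r_i,\lambda^{-1/2}\}$, we have $F(\lambda)=\lambda^{d/2}\sum_ir_i^{d-1}\ell_i$.

\medskip
\textbf{Upper bound.} Write
\[
\int_\om\partial_ju=\int_{\om_0}\partial_j\tilde u-\sum_i\int_{B_i}\partial_j\tilde u .
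\]
We apply \eqref{eq:layer} to $\om_0$ and to each $B_i$, and then use the Cauchy--Schwarz inequality. This gives $M(\lambda)\le C_\om(\lambda^{(d-1)/2}+F(\lambda))$. A single ball already contributes at least $c_\om\lambda^{(d-1)/2}$ to $F(\lambda)$ for $\lambda\ge1$. Hence $M\le C_\om F$.

\medskip
\textbf{Lower bound.} The functions
\[
\varphi_i(x):=\frac{(x-x_i)_1}{|x-x_i|}\big(r_i+\ell_i-|x-x_i|\big)_+,\qquad x\in\om,
\]
vanish outside the disjoint sets $A_i$. They satisfy
\[
\int_\om\partial_1\varphi_i=-c\,r_i^{d-1}\ell_i,\qquad\int_\om\big(|\nabla\varphi_i|^2+\lambda\varphi_i^2\big)\ls r_i^{d-1}\ell_i .
\]
Testing with finite sums of the $\varphi_i$ gives $M\gs F$.

\medskip
By monotone convergence, $\lambda^{-(d-1)/2}F(\lambda)\to\sum_ir_i^{d-1}$. With Corollary \ref{co:rates}(i), this proves the stated equivalence.

For the last claim, let $\om_0$ be a cube. For large $j$, choose disjoint cubes $Q_j\subset\om_0$ of side comparable to $j^{-2}$ that converge to a point of $\partial\om_0$. In $Q_j$, place centres on a grid of mesh $2^{-j}$. Choose the radii so small that the hypotheses hold and $\sum_ir_i^{d-1}<\infty$. Taking $j$ with $2^{-j}\le r<2^{1-j}$, we find
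\[
|\{x\in\om\mid\dist(x,\partial\om)<r\}|\ge c_\om|\log r|^{-2d}
\]
for small $r$. Thus $\partial\om$ has inner Minkowski dimension $d$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Weyl} H.~Weyl, \emph{Das asymptotische Verteilungsgesetz der Eigenwerte linearer partieller Differentialgleichungen}, Math. Ann. 71 (1912), 441--479.

\bibitem{Seeley} R.~Seeley, \emph{An estimate near the boundary for the spectral function of the Laplace operator}, Amer. J. Math. 102 (1980), 869--902.

\bibitem{Ivrii} V.~Ivrii, \emph{Second term of the spectral asymptotic expansion of the Laplace--Beltrami operator on manifolds with boundary}, Funct. Anal. Appl. 14 (1980), 98--106.

\bibitem{Courant} R.~Courant, \emph{\"Uber die Eigenwerte bei den Differentialgleichungen der mathematischen Physik}, Math. Z. 7 (1920), 1--57.

\bibitem{NS} Yu.~Netrusov and Yu.~Safarov, \emph{Weyl asymptotic formula for the Laplacian on domains with rough boundaries}, Comm. Math. Phys. 253 (2005), 481--509.

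\bibitem{Brown} R.~M.~Brown, \emph{The trace of the heat kernel in Lipschitz domains}, Trans. Amer. Math. Soc. 339 (1993), 889--900.

\bibitem{FL} R.~L.~Frank and S.~Larson, \emph{Riesz means asymptotics for Dirichlet and Neumann Laplacians on Lipschitz domains}, arXiv:2407.11808.

\bibitem{Metivier} G.~M\'etivier, \emph{Valeurs propres de probl\`emes aux limites elliptiques irr\'eguliers}, M\'em. Soc. Math. France 51--52 (1977), 125--219.

\bibitem{Lapidus} M.~L.~Lapidus, \emph{Fractal drum, inverse spectral problems for elliptic operators and a partial resolution of the Weyl--Berry conjecture}, Trans. Amer. Math. Soc. 325 (1991), 465--529.

\bibitem{KS} S.~Kombrink and L.~Schmidt, \emph{On bounds for the remainder term of counting functions of the Neumann Laplacian on domains with fractal boundary}, arXiv:2312.12308.

\bibitem{HSS} R.~Hempel, L.~Seco and B.~Simon, \emph{The essential spectrum of Neumann Laplacians on some bounded singular domains}, J. Funct. Anal. 102 (1991), 448--483.

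\bibitem{Netrusov} Yu.~Netrusov, \emph{Sharp remainder estimates in the Weyl formula for the Neumann Laplacian on a class of planar regions}, J. Funct. Anal. 250 (2007), 21--41.

\bibitem{Dietze} C.~Dietze, \emph{Semiclassical estimates for Schr\"odinger operators with Neumann boundary conditions on H\"older domains}, arXiv preprint, April 2023.

\bibitem{JMS} V.~Jak\v si\'c, S.~Molchanov and B.~Simon, \emph{Eigenvalue asymptotics of the Neumann Laplacian of regions and manifolds with cusps}, J. Funct. Anal. 106 (1992), 59--79.

\bibitem{EH} W.~D.~Evans and D.~J.~Harris, \emph{Fractals, trees and the Neumann Laplacian}, Math. Ann. 296 (1993), 493--527.

\bibitem{SS} M.~Schiffer and G.~Szeg\H{o}, \emph{Virtual mass and polarization}, Trans. Amer. Math. Soc. 67 (1949), 130--205.

\bibitem{BC} J.~Brossard and R.~Carmona, \emph{Can one hear the dimension of a fractal?}, Comm. Math. Phys. 104 (1986), 103--122.

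\bibitem{Berezin} F.~A.~Berezin, \emph{Covariant and contravariant symbols of operators}, Math. USSR Izv. 6 (1972), 1117--1151.

\bibitem{Stein} E.~M.~Stein, \emph{Singular integrals and differentiability properties of functions}, Princeton University Press, 1970.

\bibitem{Atkinson} F.~V.~Atkinson, \emph{Discrete and continuous boundary problems}, Academic Press, 1964.

\bibitem{TW} Q.~Tang and Z.~Wang, \emph{Strict Dirichlet P\'olya inequality for simply connected planar domains}, arXiv:2610.13139.

\bibitem{Baur} M.~Baur, \emph{Exact Weyl formula for rectifiable Jordan domains}, arXiv:2612.01944.

\bibitem{Kroger} P.~Kr\"oger, \emph{Upper bounds for the Neumann eigenvalues on a bounded domain in Euclidean space}, J. Funct. Anal. 106 (1992), 353--357.

\end{thebibliography}

\end{document}
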